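\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Hi}{{\cal H}}
\newcommand{\Cat}{{\sf C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newenvironment{proof}{\noindent{\bf Proof:}\hspace*{1em}}{\hspace*{\fill}$\square$\medskip}

\begin{document}
\title{Quilts, Triangles and Dimers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Continuing work of Conway \cite{Conway} and Trustrum \cite{Trustrum} on Mrs.\ Perkins's quilt, and
of Tutte \cite{Tutte} and others \cite{DH,Sz} on triangles, we find the exact exponential growth rate
in two dissection problems. The largest square that can be cut into at most $N$ squares with coprime
integer sides has side $(1.3385\ldots+o(1))^N$. For equilateral triangles the answer is
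$(1.3813\ldots+o(1))^N$.

The upper bounds come from a variational formula for the determinant of a planar Markov chain, in
terms of paths of dimer coverings. The matching constructions come from lattice cylinders, modified
near one end by a sieve.
\end{abstract}

\section{Introduction}
In \cite{Conway}, Conway studied dissections of a square into squares whose sides are integers with
no common factor. Such a dissection is called {\bf prime}, or a Mrs.\ Perkins's quilt. He showed that
the least number $f(L)$ of tiles in a prime dissection of a square of side $L>1$ exceeds $\log_2L$,
and Trustrum \cite{Trustrum} showed that $f(L)<6\log_2L$. The behavior of $f$ is Problem C3 of
\cite{CFG}. Let $S(N)$ be the largest side of a prime dissection with at most $N$ tiles. Wynn
\cite{Wynn} computed $S(N)$ for $N\le18$. The best upper bound we know of is $1.3563^N$, which follows
from the electrical theory of Brooks, Smith, Stone and Tutte \cite{BSST} together with Stoimenow's
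bound \cite{St} on spanning trees of planar graphs.

The corresponding theory for equilateral triangles is due to Tutte \cite{Tutte}, who replaced the
electrical network by a directed graph. Let $T(N)$ be the largest side of an equilateral triangle with
a prime dissection into at most $N$ equilateral triangles. These dissections correspond to spherical
latin trades \cite{DHK}. They were enumerated up to $20$ tiles in \cite{DH}, and Szabados \cite{Sz}
constructed one with $O(\log L)$ tiles for every side $L$. McCourt's estimate \cite{McC} for the
associated directed graphs gives $T(N)=O(1.431^N)$. In neither problem was the growth rate known.

Here we determine both rates. Let $\Lambda(\theta)=-\int_0^\theta\log|2\sin\alpha|\,d\alpha$ be the
Lobachevsky function, let $\Cat=2\Lambda(\pi/4)$ be Catalan's constant, and put
$$\gamma=e^{\Cat/\pi}=1.33851\ldots,\qquad \beta=e^{3\Lambda(\pi/3)/\pi}=1.38135\ldots.$$
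We prove (Theorem \ref{main}) that
$$\gamma^{N-o(N)}\le S(N)\le\gamma^N,\qquad \beta^{N-o(N)}\le T(N)\le\beta^N.$$
Thus Conway's bound improves to $f(L)\ge(\pi/\Cat)\log L=(2.377\ldots)\log_2L$, and this constant is
best possible. We do not determine $\limsup f(L)/\log L$.

The side of a prime dissection divides the number of spanning trees of an associated planar graph, so
there are two things to do. First we need bounds on numbers of trees with exact constants. Such bounds
were asked for by Kenyon \cite[Problem 2]{K96} in the undirected case and studied by McCourt
\cite{McC} in the directed case. We prove what we need in Sections \ref{var} and \ref{trees}. The
expression that appears there is the one Kenyon \cite{K02} found for isoradial graphs. Second, we need
graphs with nearly the largest number of trees for which almost none of this number is lost when the
dissection is reduced to lowest terms. Lattice pieces have many trees, but their symmetry produces
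large common factors. In Section \ref{diss} we remove these factors at the cost of $o(N)$ tiles.

\section{Definitions}
\subsection{Dimaps and trees}
A {\bf dimap} is a connected directed graph in the sphere, with at least one arc, in which incoming
and outgoing arcs alternate around every vertex. Loops and multiple arcs are allowed. Its Laplacian
sends a function $y$ to the function $v\mapsto\sum_{v\to v'}(y(v)-y(v'))$. Deleting the row and column
of a root vertex gives the {\bf reduced Laplacian} $\Delta$. By the matrix-tree theorem,
$\tau=\det\Delta$ counts spanning trees directed towards the root. It does not depend on the root,
because in-degrees equal out-degrees.

A connected plane graph with $m$ edges becomes a dimap with $2m$ arcs when each edge is replaced by a
clockwise digon. This changes neither $\Delta$ nor $\tau$.

\subsection{Cubic maps}
A {\bf cubic map} is a connected $3$-regular bipartite plane multigraph $G$ whose faces are colored
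$1,2,3$ so that {\bf adjacent} faces (those with a common edge) have different colors. Let $G$ have
$t$ white vertices, $t$ black vertices and $n_i$ faces of color $i$, so that $n_1+n_2+n_3=t+2$. An
edge has color $i$ if it borders no face of color $i$. The edges of color $i$ form a perfect matching
$M_i$. The graph has no bridge, so its faces are bounded by simple cycles.

Direct each edge $e$ from white to black, and let $e^+,e^-$ be the faces on its left and right.
Reflecting if necessary, we assume that when $e$ has color $i$ these faces have colors $i-1$ and $i+1$
modulo $3$.

Shrinking every face of color $i$ to a point leaves a dimap $D_i$ whose $t$ arcs are the edges of
$M_i$. Every dimap is the $D_1$ of a cubic map: replace each vertex by a small cycle bounding a face
of color $1$, and color the old faces $2$ or $3$ according to their orientation. For a plane graph
with $m$ edges we give the digons color $3$. Then $t=2m$ and $n_1+n_2=m+2$.

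The next lemma is a form of Tutte's trinity theorem \cite{Tutte}. Given $a_1+a_2+a_3=0$, let $K$ be
the white-to-black adjacency matrix of $G$ with weight $a_i$ on edges of color $i$. Its rows and
columns sum to zero, so its minors of size $t-1$ agree up to sign. Let $\det'K$ be one of them.

\begin{lem}\label{trinity}
The numbers $\tau(D_i)$ have a common value $\tau(G)$, and
$|\det'K|=\tau(G)\prod_i|a_i|^{n_i-1}$.
\end{lem}
\begin{proof}
When $a_i=0$, the matrix $K$ splits into $n_i$ singular blocks, one for each face of color $i$. So
$a_i^{n_i-1}$ divides $\det'K$. Since $\sum(n_i-1)=t-1$, the minor is a constant times
$\prod a_i^{n_i-1}$.

Take $(a_1,a_2,a_3)=(-\epsilon,-1,1+\epsilon)$ and contract the edges of $M_3$. Then $K$ is the
Laplacian of a directed graph in which the arcs of weight $1$ form $n_1$ disjoint cycles, joined by
arcs of weight $\epsilon$ in the pattern of $D_1$. A directed spanning tree uses at least $n_1-1$ arcs
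of weight $\epsilon$, and those using exactly this many correspond bijectively to the trees of $D_1$.
So the constant is $\pm\tau(D_1)$. The other colors are symmetric.
\end{proof}

To form a {\bf connected sum} of two cubic maps, delete a white vertex from one and a black vertex
from the other, and join the loose edges of equal color. The numbers $t-1$ and $n_i-1$ add. The number
$\tau$ multiplies, since the reduced Laplacian of $D_1$, rooted at the merged face, is block
triangular.

\subsection{Matchings and heights}
Fix an outer face and a perfect matching $M_0$ of a cubic map. For a function $u$ on faces put
$du(e)=u(e^+)-u(e^-)$. The {\bf height function} $h_M$ of a perfect matching $M$ vanishes on the outer
face and satisfies $dh_M=\one_M-\one_{M_0}$. An integer function $u$ vanishing on the outer face is a
height function exactly when $\one_{M_0}+du\ge0$. Hence maxima and minima of height functions are
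height functions. Let $M_+$ and $M_-$ be the highest and lowest matchings, with heights
$h_+\ge0\ge h_-$.

For a cycle $C$, let $\one_C^\circ$ be the indicator of the faces inside $C$. The difference
$h_{M'}-h_M$ is a sum of terms $\pm\one_C^\circ$ over the cycles $C$ of the symmetric difference
$M\oplus M'$. We call $C$ {\bf rising} or {\bf falling} according to the sign. Switching $M$ along any
set of these cycles gives a perfect matching. To {\bf raise} a face $f$ is to pass from $h_M$ to
$h_M+\one_f$, when this is a height function. The following fact is standard \cite{Propp}.

\begin{lem}\label{flips}
If $h_M\le h_{M'}$, one can pass from $M$ to $M'$ by raising one face at a time.
\end{lem}
\begin{proof}
Let $a=h_{M'}-h_M\neq0$. If $a(f)>0$ and $f$ cannot be raised, there is an edge $e\notin M$ with
$e^-=f$, and then $a(e^+)\ge a(f)>0$. If no face in the support of $a$ can be raised, we obtain in this
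way a dual cycle crossing only edges outside $M$, all with their white ends on the same side. Every
perfect matching contains the same number of edges of such a cut, namely none. This is impossible,
since each edge lies in some $M_i$.
\end{proof}

Write $\la u,v\ra=\sum_fu(f)v(f)$, and define
$$\kappa_M(f)=|M\cap\partial f|-\tfrac12|\partial f|+1,\qquad
\omega(u,v)=\sum_e\big(u(e^+)v(e^-)-u(e^-)v(e^+)\big).$$
We have $\kappa_M(f)\le1$, with equality exactly when $\partial f$ is $M$-alternating, and the sum of
$\kappa_M$ over all faces is $2$. We abbreviate $\kappa_{M_0},\kappa_{M_\pm}$ to
$\kappa_0,\kappa_\pm$. The form $\omega$ is skew and couples only adjacent faces. Each face is $e^+$
as often as it is $e^-$, so $\omega$ vanishes on constants and
$\omega(u,\one_f)=\sum_{e\in\partial f}du(e)$. Therefore
\begin{equation}\label{kappa}
\la\kappa_{M'}-\kappa_M,v\ra=\omega(h_{M'}-h_M,v).
\end{equation}
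If $C$ is $M$-alternating, the vertices strictly inside $C$ are matched among themselves, and Euler's
formula gives
\begin{equation}\label{euler}
\la\kappa_M,\one_C^\circ\ra=1.
\end{equation}
Together, (\ref{kappa}) and (\ref{euler}) show that $\omega(\one_C^\circ,\one_{C'}^\circ)=0$ for any
two cycles $C,C'$ of $M\oplus M'$.

\section{A variational formula for planar Markov chains}\label{var}
\subsection{Paths of matchings and their action}
Give each edge $e\notin M_0$ a weight $\nu_e>0$, and give the edges of $M_0$ weight $1$. Let
$\nu(M)=\prod_{e\in M}\nu_e$. Then $\log\nu(M)=\la\phi,h_M\ra$, where
$\phi(f)=\sum_ed\one_f(e)\log\nu_e$. Contracting $M_0$ gives a weighted directed graph. Let $P$ be its
adjacency matrix, and assume that $P$ has spectral radius less than $1$. Collections of disjoint
directed cycles correspond to perfect matchings $M$, through $M\oplus M_0$. So (\ref{euler}) gives
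\begin{equation}\label{det}
\det(I-P)=\sum_M(-1)^{\la\kappa_0,h_M\ra}\nu(M).
\end{equation}

A {\bf path with gap $g\ge0$} is a compactly supported step function $s\mapsto h(s)$ on $\R$, whose
values are height functions, which vanishes on $(-g,0)$ and is nonincreasing on each of
$(-\infty,-g)$ and $(0,\infty)$. Let $M(s)$ be the matching with height $h(s)$. The {\bf action} of
the path is
\begin{equation}\label{action}
A_g(h)=\frac12\iint\frac{\omega(h(s),h(s'))}{s-s'}\,ds\,ds'
+\int\la\phi,h(s)\ra\,ds+\int\la\kappa_0,h(s)\ra\log\Big|\frac{s+g}s\Big|\,ds.
\end{equation}
The integrals converge absolutely, because $\omega$ is skew. Dilating the path and its gap by a factor
multiplies the action by the same factor. The main result of this section is the following.

\begin{thm}\label{varthm}
The maximum of $A_1$ over all paths with gap $1$ is $-\log\det(I-P)$.
\end{thm}

We prove this in three steps, using two other expressions for the action. Put $\psi(x)=x\log|x|$.
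Suppose that $h$ has jumps $u_j=h(x_j-)-h(x_j+)$ at points $x_j$. Since $\sum u_j=0$, integration
gives
\begin{equation}\label{jumps}
A_g=-\sum_{j<k}\omega(u_j,u_k)\psi(x_j-x_k)
+\sum_j\Big(\la\phi,u_j\ra x_j+\la\kappa_0,u_j\ra\big(\psi(x_j+g)-\psi(x_j)\big)\Big).
\end{equation}
This remains valid if a jump is written as a sum of several jumps at the same point.

Next, give each face $f$ exactly $h_+(f)$ {\bf particles} in $[0,\infty)$ and $|h_-(f)|$ particles in
$(-\infty,-g]$. Place them so that for $s>0$ the number $h(s)(f)$ counts the particles of $f$ to the
right of $s$, and for $s<-g$ the number $-h(s)(f)$ counts those to the left of $s$. Unused particles
sit at the ends of the gap. The jumps of $h$ are then $\one_f$ at each particle of $f$, together with
$-h_+$ at $0$ and $h_-$ at $-g$. For particles $x,x'$ of faces $f,f'$, write $\phi(x)$ for $\phi(f)$,
$\omega(x,x')$ for $\omega(\one_f,\one_{f'})$, and so on. By (\ref{kappa}), formula (\ref{jumps})
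becomes
\begin{align}
A_g={}&-\sum_{\{x,x'\}}\omega(x,x')\psi(x-x')
+\sum_x\Big(\phi(x)x+\kappa_-(x)\psi(x+g)-\kappa_+(x)\psi(x)\Big)\nonumber\\
&-g\la\phi,h_-\ra-\la\kappa_-,h_+-h_-\ra\psi(g).\label{particles}
\end{align}
In the coordinates given by $g$ and the particles, the paths form a closed cone on which the action
is continuous.

\subsection{Separated critical paths}
A path with gap $1$ is {\bf separated} if no particle is at $0$ or $-1$, and particles at a common
point belong to distinct, nonadjacent faces. At a separated path each particle can be moved a little
in either direction, and (\ref{particles}) is smooth.

The next proof uses a cancellation of poles familiar from the Bethe ansatz and from Nekrasov's
$qq$-characters \cite{Nek}. The exponents $-\kappa_M$ are the face exponents of Speyer \cite{Sp}.

\begin{lem}\label{critical}
At a separated critical point of $A_1$ we have $A_1=-\log\det(I-P)$.
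\end{lem}
\begin{proof}
For a bounded face $f$ define
$$X_f(z)=(-1)^{\kappa_0(f)}e^{\phi(f)}(z+1)^{\kappa_-(f)}z^{-\kappa_+(f)}
\prod_x(z-x)^{\omega(x,f)}.$$
The exponents sum to zero by (\ref{kappa}). So the derivative of (\ref{particles}) with respect to a
particle $x$ of $f$ is $\log|X_f(x)|$. Counting negative factors and using (\ref{kappa}), we see that
the sign of $X_f(s)$ at a generic real point $s\notin[-1,0]$ is $(-1)^{\kappa_{M(s)}(f)}$. For $s$
near a particle $x$ of $f$, the face $f$ is alternating in $M(s)$. Therefore
\begin{equation}\label{bethe}
X_f(x)=-1\quad\hbox{for every particle $x$ of $f$.}
\end{equation}

For a perfect matching $M$ put
$$Z_M(z)=(-1)^{\la\kappa_0,h_M\ra}\nu(M)\,z^{\la\kappa_+,h_+-h_M\ra}(z+1)^{\la\kappa_-,h_M-h_-\ra}
\prod_x(z-x)^{-\kappa_M(x)}.$$
Raising $f$ multiplies $Z_M$ by $X_f$. The degree of $Z_M$ is
$$\la\kappa_+-\kappa_M,h_+-h_M\ra+\la\kappa_--\kappa_M,h_M-h_-\ra,$$
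which is zero by (\ref{kappa}) and skewness. By (\ref{det}), the rational function $Z=\sum_MZ_M$ thus
has the value $\det(I-P)$ at infinity.

We claim that $Z$ has no poles. In $h_M-h_+$ every cycle is falling, since switching $M_+$ along a
rising one would give a higher matching. By (\ref{euler}), the exponent of $z$ in $Z_M$ is therefore
the number of cycles of $M\oplus M_+$. Likewise the exponent of $z+1$ is the number of cycles of
$M\oplus M_-$. So there is no pole at $0$ or $-1$, and $Z(-1)=Z_{M_-}(-1)$.

Now let ${\cal F}$ be the set of faces with a particle at a point $x$. Group together the matchings
that differ by switching boundaries of faces in ${\cal F}$. These faces are nonadjacent, so the
subset ${\cal F}'\subset{\cal F}$ of alternating faces is the same throughout a group, and the sum
over the group of $M$ is
$$Z_M\prod_{f\in{\cal F}'}(1+X_f^{\pm1}).$$
The order of the pole of $Z_M$ at $x$ is $\sum_{f\in{\cal F}}\kappa_M(f)\le|{\cal F}'|$. Each factor of
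the product vanishes at $x$ by (\ref{bethe}). This proves the claim.

It follows that $Z$ is constant, so $\det(I-P)=Z_{M_-}(-1)$. Finally, by homogeneity the action at a
critical point equals $\partial A_g/\partial g$ at $g=1$. From (\ref{particles}) this is
$$\sum_x\kappa_-(x)\log|x+1|-\la\phi,h_-\ra=-\log|Z_{M_-}(-1)|.$$
\end{proof}

\subsection{Maxima are separated}
\begin{lem}\label{separated}
A path which maximizes $A_1$ is separated.
\end{lem}
\begin{proof}
Suppose that there is a particle at $0$, so that $M=M(0+)$ is not $M_+$. By Lemma \ref{flips} some face
$f$ can be raised in $M$. Move one particle of $f$ from $0$ to a small $\eta>0$. By (\ref{particles})
and (\ref{kappa}) the action changes by $-\kappa_M(f)\psi(\eta)+O(\eta)$, which is positive since
$\kappa_M(f)=1$. At $-1$, lower a face in the same way.

Now consider a jump at a point $x\notin[-1,0]$. Let $M=M(x+)$, $M'=M(x-)$ and $a=h_{M'}-h_M\ge0$. Put
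$R=\{a\ge1\}$, $B=\{a=1\}$ and $b=\one_{\{a\ge2\}}$. Values of $a$ on adjacent faces differ by at most
$1$, so it is enough to show that $R$ contains no two adjacent faces. Suppose that it does.

The boundary of each set $\{a\ge k\}$ is a union of cycles of $M\oplus M'$. Hence $\omega(b,a)=0$, and
$$h_M\ \le\ h_M+b\ \le\ h_M+\one_R\ \le\ h_{M'}-b\ \le\ h_{M'}$$
are all height functions. Call a face of $R$ {\bf mixed} if some but not all of its edges are in
$\partial R$. Mixed faces lie in $B$, and by our assumption there is at least one. Pass from $h_M+b$ to
$h_M+\one_R$ by raising the faces of $B$ one at a time. Let $U$ be the set of faces raised up to and
including the first mixed face $f$. We claim that
\begin{equation}\label{touch}
\omega(\one_U,\one_R)\ge1.
\end{equation}
For any face $f'$, the number $\omega(\one_{f'},\one_R)$ is the number of edges of $M$, minus the
number of edges of $M'$, in $\partial f'\cap\partial R$. This is zero for the faces of $U$ other than
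$f$. The set $\partial f\cap\partial R$ is a nonempty union of paths, and it suffices to show that
each of them has an edge of $M$ at both ends. If not, the next edge $e$ along $\partial R$ is in $M$
and not in $\partial f$. It borders a mixed face other than $f$, which has not yet been raised. So $e$
is still in the current matching when $f$ is raised. This is impossible, because $\partial f$ is
alternating at that moment and contains an end of $e$. This proves (\ref{touch}).

Let $\eta=\epsilon^2$ be small. Replace the jump $a$ at $x$ by the four jumps
$$b\ \hbox{ at }x+\epsilon,\qquad\one_U\ \hbox{ at }x+\eta,\qquad a-2b-\one_U\ \hbox{ at }x,\qquad
b\ \hbox{ at }x-\epsilon.$$
The result is again a path. In (\ref{jumps}), the terms which are smooth in these four positions change
by $O(\eta)$, since the first-order contributions of the two jumps $b$ cancel. The terms involving two
of the four jumps add up to
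\begin{align*}
&\omega(b,\one_U)\big(\psi(\epsilon+\eta)-\psi(\epsilon-\eta)\big)-\omega(\one_U,a-2b)\psi(\eta)\\
&\qquad=\omega(\one_U,a-b)\,\eta\log(1/\eta)+O(\eta).
\end{align*}
The function $a-b-\one_R$ is supported on $\{a\ge3\}$, and no face there is adjacent to a face of $U$.
So by (\ref{touch}) the action increases, a contradiction.
\end{proof}

\subsection{The maximum is attained}
\begin{lem}\label{attained}
The action $A_1$ has a maximum.
\end{lem}
\begin{proof}
Put $\|h\|=\int|M(s)\setminus M_0|\,ds$. This is comparable to the largest distance from a particle to
the gap. Replacing $P$ by $\lambda P$ replaces the action by
$A_g^\lambda=A_g+\|h\|\log\lambda$. Let $\mu$ be the maximum of $A_0$ on the compact set of paths with
gap $0$ and $\|h\|=1$. By continuity and homogeneity,
$A_1^\lambda(h)\le(\mu+\log\lambda+o(1))\|h\|$ as $\|h\|\to\infty$. So $A_1^\lambda$ has a maximum
whenever $\lambda<\lambda_0=e^{-\mu}$. We must show that $\lambda_0>1$.

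Suppose that $\lambda_0\le1$. For $\lambda<\lambda_0$, Lemmas \ref{critical} and \ref{separated} give
$A_1^\lambda\le-\log\det(I-\lambda P)\le-\log\det(I-P)$. Letting $\lambda\to\lambda_0$ and dilating,
\begin{equation}\label{linear}
A_g^{\lambda_0}\le-g\log\det(I-P)\quad\hbox{for all paths with gap $g>0$.}
\end{equation}
Choose a nonzero path $h$ with gap $0$ and $A_0^{\lambda_0}(h)=0$. Let $M=M(0-)$, $M'=M(0+)$ and
$a=h_{M'}-h_M$. Then $a\ge0$ and $a\ne0$, so the number $p$ of rising cycles is positive. Let $b$ be
the sum of $\one_C^\circ$ over the falling cycles. Then $h_{M'}+b$ and $h_M-b$ are height functions,
$\omega(b,a)=0$, and $\la\kappa_{M'},a+b\ra=p$ by (\ref{euler}).

Let $g=\epsilon^2$ be small. Modify $h$ to equal $h_{M'}+b$ on $(0,\epsilon)$, zero on $(-g,0)$, and
$h_M-b$ on $(-\epsilon,-g)$. This is a path with gap $g$. Its jumps near the origin are $b$ at
$\pm\epsilon$, $u=-h_{M'}-b$ at $0$, and $v=h_M-b$ at $-g$. Note that $\omega(b,u+v)=0$. As in the
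previous proof, the smooth terms of (\ref{jumps}) change by $O(g)$. The other terms contribute
\begin{align*}
&-\omega(b,v)\big(\psi(\epsilon+g)-\psi(\epsilon-g)\big)-\omega(u,v)\psi(g)\\
&\qquad+\la\kappa_0,b\ra\big(\psi(\epsilon+g)-\psi(\epsilon-g)\big)+\la\kappa_0,u+v\ra\psi(g).
\end{align*}
Since $\psi(\epsilon+g)-\psi(\epsilon-g)=\psi(g)+O(g)$, this is $\psi(g)$ times
$$-\omega(b+u,v)+\la\kappa_0,b+u+v\ra=-\omega(h_{M'},a+b)-\la\kappa_0,a+b\ra=-p,$$
up to $O(g)$. So the new path has action $pg\log(1/g)+O(g)$, contradicting (\ref{linear}).
\end{proof}

Theorem \ref{varthm} follows from Lemmas \ref{critical}, \ref{separated} and \ref{attained}.

\section{Bounds on trees from rotating paths}\label{trees}
Any path gives an upper bound for $\det(I-P)$. We will use a path which runs many times through the
three matchings $M_3,M_2,M_1$.

\subsection{Two oscillating functions}
Fix $0<\theta<\pi/2$ and a positive integer $\ell$. Put
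$$V(s)=\cot\theta\,\cot(\ell\,{\rm arccot}\,s),\qquad0<{\rm arccot}\,s<\pi.$$
This is a rational function of degree $\ell$. It increases between its poles and is asymptotic to
$s\cot\theta/\ell$ at infinity. Let $\chi_1$ and $\chi_2$ be the indicators of $\{-1<V<0\}$ and
$\{0<V<1\}$. Let $J=(-1,0)$, and let $\hat\chi_i=\chi_i\one_{\R\setminus J}$. Define
\begin{align*}
q&=\iint\frac{\hat\chi_2(s)\hat\chi_1(s')}{s-s'}\,ds\,ds'-\log2\int(\hat\chi_1+\hat\chi_2),\\
r_i&=\int\hat\chi_i(s)\log\Big|\frac{s+1}s\Big|\,ds.
\end{align*}

\begin{lem}\label{limits}
As $\ell\to\infty$ we have $r_1\to\log\cos\theta$, $r_2\to-\log\cos\theta$, and
$$q\to-\frac{2\Lambda(\theta)-\Lambda(2\theta)}\pi+\frac{2\theta}\pi\log(2\cos\theta).$$
\end{lem}
\begin{proof}
Let $\Hi\chi(s)={\rm p.v.}\int\chi(s')\,ds'/(s-s')$. Comparing zeros, poles and values at infinity,
$$\Hi\chi_1=\log\Big|\frac{V+1}V\Big|,\qquad\Hi\chi_2=\log\Big|\frac V{V-1}\Big|.$$
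The sum of the $\ell$ real solutions of $V(s)=v$ is an affine function of $v$ with slope
$\ell\tan\theta$. This gives Boole's identity $\int\Phi(V(s))\,ds=\ell\tan\theta\int\Phi(v)\,dv$.
Since $\int_0^1\log((v+1)/v)\,dv=2\log2$, it follows that
$\int\chi_2\Hi\chi_1=\log2\int(\chi_1+\chi_2)$. Subtracting this from the definition of $q$, we get
\begin{equation}\label{q}
q=-\int_J\chi_2\Hi\chi_1+\int_J\chi_1\Hi\hat\chi_2+\log2\int_J(\chi_1+\chi_2).
\end{equation}
Also $r_i=-\int_J\Hi\hat\chi_i$.

By periodic averaging, each of the functions $\Phi(V)$ occurring here converges weakly in $L^2$, on
bounded intervals, to the constant
$\frac1\pi\int_{-\pi/2}^{\pi/2}\Phi(\cot\theta\tan\alpha)\,d\alpha$. This constant is the Poisson
integral of $\Phi$ at $i\cot\theta$. Hence $\chi_i\to\theta/\pi$, $\Hi\chi_2\to\log\cos\theta$ and
$\Hi\chi_1\to-\log\cos\theta$ weakly. Since $\Hi$ is bounded on $L^2$,
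$$\Hi\hat\chi_2=\Hi\chi_2-\Hi(\chi_2\one_J)\longrightarrow\log\cos\theta-\frac\theta\pi\Hi\one_J$$
weakly in $L^2(J)$, and similarly for $\hat\chi_1$. As $\int_J\Hi\one_J=0$, this gives the limits of
$r_1$ and $r_2$.

The last convergence also holds in $L^1(J)$. Indeed, fix $s_0\in J$. For $s\in J$ the kernel
$(s-s')^{-1}-(s_0-s')^{-1}$ is integrable over $s'\notin J$, and its norm is an integrable function
of $s$. So $\Hi\hat\chi_2-\Hi\hat\chi_2(s_0)$ converges in $L^1(J)$ by dominated convergence, and the
weak limit determines the limit of the constants $\Hi\hat\chi_2(s_0)$. Thus the second term of
(\ref{q}) tends to $(\theta/\pi)\log\cos\theta$. The third tends to $(2\theta/\pi)\log2$. Finally
$$\int_J\chi_2\Hi\chi_1\longrightarrow
\frac1\pi\int_0^\theta\log\frac{\sin(\alpha+\theta)}{\cos\theta\sin\alpha}\,d\alpha
=\frac{2\Lambda(\theta)-\Lambda(2\theta)}\pi-\frac\theta\pi\log\cos\theta.$$
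\end{proof}

\subsection{The rotating path}
\begin{lem}\label{rough}
There is a constant $c$, depending only on $\ell$ and $\theta$, such that every cubic map satisfies
$$\log\tau\le(n_1+n_2)\log2-tq-n_1r_2+n_2r_1+c.$$
\end{lem}
\begin{proof}
In this proof $O(1)$ denotes a quantity bounded in terms of $\ell$ and $\theta$.

The height of the outer face cannot change, so we first move that face far away. Take a chain of
$3\ell+9$ cubes, joined by connected sums at antipodal vertices, and form its connected sum with the
given map at one end. This does not decrease $\tau$, and it changes $t$ and the $n_i$ by $O(1)$. So it
suffices to treat the new map. As outer face take the face of color $3$ at the free end of the chain.
Let $\delta$ be the distance from it in the dual graph. Call a face {\bf exceptional} if
$\delta<3\ell+9$. There are $O(1)$ exceptional faces, each with at most six sides.

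Take $M_0=M_3$. Let $v$ equal $\frac13,-\frac13,0$ on faces of color $1,2,3$, so that
$\one_{M_0}+dv=\frac13$. Then $\lfloor v\pm\delta/3\rfloor$ are height functions. Hence
$h_+\ge\ell+1$ and $h_-\le-\ell-1$ on all faces which are not exceptional.

Give weight $\frac12$ to the edges outside $M_3$. The resulting matrix is stochastic and irreducible.
Halve one of its rows to obtain $P$, which has spectral radius less than $1$. By linearity in that row
and Lemma \ref{trinity},
\begin{equation}\label{dettau}
\det(I-P)=\tfrac12\,\tau\,2^{-(n_1-1)-(n_2-1)}.
\end{equation}

Let $H(s)$ equal $\hat\chi_2(s),-\hat\chi_1(s),0$ on faces of color $1,2,3$. It is the height function
of $M_2$ where $\hat\chi_2=1$, of $M_1$ where $\hat\chi_1=1$, and of $M_3$ elsewhere. For $s>0$ let
$k(s)$ be the number of zeros of $V$ in $(s,\infty)$. For $s<-1$ let $k(s)$ be minus the number of
zeros in $(-\infty,s)$. As $s$ decreases, $H+k$ increases by $1$ on the faces of color $1$, $3$, $2$ in
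turn, when $V$ passes through $1,0,-1$. So $H+k$ is nonincreasing on each side of $J$. It has compact
support, and $|H+k|\le\ell+1$. Therefore
$$h=\min(H+k,h_+)\ \hbox{ on }(0,\infty),\qquad h=\max(H+k,h_-)\ \hbox{ on }(-\infty,-1)$$
defines a path with gap $1$, and $h=H+k$ on all faces which are not exceptional.

Replacing $h$ by $H+k$ affects only $O(1)$ edges and faces, and so changes (\ref{action}) by $O(1)$.
Removing $k$ also changes it by $O(1)$, because $\omega$ and $d$ vanish on constants and
$\sum_f\kappa_0(f)=2$. Now
\begin{align*}
\omega(H(s),H(s'))&=t\big(\hat\chi_2(s)\hat\chi_1(s')-\hat\chi_1(s)\hat\chi_2(s')\big),\\
\la\phi,H\ra&=-\big(t\log2+O(1)\big)(\hat\chi_1+\hat\chi_2),\\
\la\kappa_0,H\ra&=n_1\hat\chi_2-n_2\hat\chi_1.
\end{align*}
The last line holds because faces of colors $1$ and $2$ are $M_3$-alternating. Thus
$A_1(h)=tq+n_1r_2-n_2r_1+O(1)$. The lemma follows from Theorem \ref{varthm} and (\ref{dettau}).
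\end{proof}

\begin{thm}\label{treebound}
A dimap with $t$ arcs has $\tau\le\beta^{t-1}$. A connected plane graph with $m$ edges has
$\tau\le\gamma^{2m}$.
\end{thm}
\begin{proof}
Apply Lemma \ref{rough} to the connected sum of $j$ copies of a cubic map, divide by $j$, and let
$j\to\infty$. This removes the constant $c$ and replaces $t,n_i$ by $t-1,n_i-1$. Now let
$\ell\to\infty$. By Lemma \ref{limits},
$$\log\tau\le\frac{t-1}\pi\big(2\Lambda(\theta)-\Lambda(2\theta)\big)
+\Big(n_1+n_2-2-\frac{2\theta(t-1)}\pi\Big)\log(2\cos\theta).$$
For $\theta=\pi/3$ this is the first assertion, since $\Lambda(2\pi/3)=-\Lambda(\pi/3)$. For a plane
graph take $\theta=\pi/4$, $t=2m$ and $n_1+n_2=m+2$. The right side is then
$(2m-1)\Cat/\pi+\frac14\log2$, which is less than $2m\Cat/\pi$.
\end{proof}

\section{Prime dissections}\label{diss}
\subsection{Trees from dissections}
The next two lemmas are essentially contained in \cite{BSST} and \cite{Tutte,DHK}. We give proofs
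which allow four squares, or six triangles, to meet at a point.

\begin{lem}\label{divide}
Consider a prime dissection with $N$ tiles and side $L$. For squares, $L^2$ divides $\tau$ for some
connected plane graph with $N$ edges. For triangles, $L$ divides $\tau$ for some dimap with $N+1$ arcs.
\end{lem}
\begin{proof}
The sides of the tiles are parallel to those of the region, and we take the bottom side to be
horizontal. A {\bf segment} is a component of the union of the horizontal sides of tiles.

For squares, the segments are the vertices of a connected plane graph whose edges are the tiles. Take
the bottom as root, and let $o$ be the top. The height $y$ of a segment is an integer, and
$\Delta y=L\one_o$. So the symmetric matrix $\Gamma=\Delta^{-1}$ satisfies $\Gamma(o,v)=y(v)/L$ and
$\Gamma(o,o)=1$. By Jacobi's identity, $\tau$ times any minor of $\Gamma$ is an integer. In particular
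$\tau\Gamma(u,v)$ and $\tau\big(\Gamma(u,v)-y(u)y(v)/L^2\big)$ are integers. Hence $L^2$ divides
$\tau y(u)y(v)$ for all $u,v$. The heights have no common factor, so $L^2$ divides $\tau$.

For triangles, take as vertices the segments and the top corner $o$. Draw an arc across each tile from
its horizontal side to its apex, and one more arc from $o$ to the bottom outside the triangle. A point
with no horizontal tile side at it lies in the interior of a tile or between two straight angles, unless
it is $o$. So every other apex lies on a segment. On either side of a segment, two consecutive
horizontal sides have exactly one apex between them. At an end of a segment, other than a bottom corner,
there are two corners with horizontal sides, one straight angle and one apex. Thus incoming and
outgoing arcs alternate.

Let $y$ be the height in units of $\sqrt3/2$. The tiles standing on an interior segment and the tiles
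hanging from it have the same total width, so $y$ is harmonic there. It changes along every arc, so by
the maximum principle the graph is connected. With the bottom as root we again have
$\Delta y=L\one_o$, so $\tau y/L$ is integral. Hence $L$ divides $\tau$ times the side of every tile,
and so divides $\tau$.
\end{proof}

\subsection{Dissections from dimaps}
For an arc or edge $e$ from $u$ to $v\neq u$, let $b_e=\one_v-\one_u$, with the root coordinate
deleted. The {\bf resistance} of $e$ is the rational number $\rho=b_e^T\Delta^{-1}b_e$.

\begin{lem}\label{build}
If an arc of a dimap with $t$ arcs has resistance $\rho$, there is a prime dissection of a triangle
with at most $t$ tiles whose side is a multiple of the denominator of $\rho$. If a connected plane
graph has $m$ edges and one of them, not a bridge, has resistance $\rho$, the same holds for a square
with at most $2m$ tiles.
\end{lem}
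\begin{proof}
We start with squares. After the edge is deleted, its ends lie on a common face and the effective
resistance between them is $\rho/(1-\rho)$. By the theorem of \cite{BSST}, a planar network of unit
resistors with its poles on one face gives a rectangle, with ratio of sides equal to the effective
resistance, tiled by one square for each edge carrying current. So a $\rho\times(1-\rho)$ rectangle is
tiled by at most $m-1$ rational squares. Two copies of it, together with squares of sides $\rho$ and
$1-\rho$, tile the unit square. When this dissection is scaled to be prime, its side $L$ has
$L\rho\in\Z$.

For triangles, write the dimap as the $D_1$ of a cubic map. Let the given arc go from the face $u$ to
the face $v$, along the edge from $w_0$ to $b_0$. For a function $y$ on faces and a vertex $x$, let
$\sigma(x)$ be the sum of $y$ over the three faces at $x$. Around any face, the white vertices and the
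black vertices have the same sum of $\sigma$. Along an edge $wb$ of color $1$, the difference
$\sigma(w)-\sigma(b)$ is the drop of $y$ along the corresponding arc. So the Laplacian of $y$ on $D_1$,
at a face $f$, equals
$$\sum_{b\in\partial f}\sigma(b)-\sum_{wb\in M_1,\ w\in\partial f}\sigma(b).$$
The same holds for the other colors. If $\sigma$ vanishes on all black vertices, then $y$ is therefore
constant on each color class. So the map from $y$ to the $t$ black values of $\sigma$ has kernel of
dimension $2$, and is onto. Choose a rational $y$ with $\sigma(b_0)=1$ and $\sigma(b)=0$ for all other
black vertices $b$. Its Laplacian on $D_1$ is $\one_v-\one_u$. Hence $y(v)-y(u)=\rho$ and
$\sigma(w_0)=1-\rho$.

In the plane $\xi_1+\xi_2+\xi_3=0$, assign to a face $f$ of color $i$ the line $\xi_i=y(f)$, and to an
edge the intersection of the lines of its two faces. The points of the edges of colors $1,2,3$ at a
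vertex $x$ form a triangle $\triangle(x)$. It is homothetic with ratio $\sigma(x)$ to a fixed
equilateral triangle, so all the nondegenerate $\triangle(x)$ have the same orientation. We now count
how often a point is covered, as in \cite[Section 4.2]{KS}. The sides of triangles lying on the line
of a face $f$ and belonging to vertices of $f$, with those of black vertices reversed, form a closed
path in that line. Therefore
$\sum_w\partial\triangle(w)=\sum_b\partial\triangle(b)=\partial\triangle(b_0)$ as chains in the plane.
Taking winding numbers, we see that the nondegenerate white triangles tile $\triangle(b_0)$. When this
dissection is scaled to be prime, its side $L$ has $L(1-\rho)\in\Z$.
\end{proof}

\subsection{Cylinders}
Fix $W\ge3$. Take vertices $(j,a)$ with $0\le j\le n+1$ and $a\in\Z/W\Z$. In the {\bf triangular
cylinder}, $(j,a)$ has arcs to $(j,a+1)$, $(j+1,a)$ and $(j-1,a-1)$, when these exist. In the
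{\bf square cylinder}, it has edges to $(j,a\pm1)$ and $(j\pm1,a)$. In both cases we shrink the layers
$0$ and $n+1$ to single vertices and discard the resulting loops. Layer $0$ is the root. The triangular
cylinder is a dimap with $t_n=3Wn+2W$ arcs. The square cylinder is a plane graph with $t_n/2$ edges,
where $t_n=4Wn+2W$. In either case let $\tau_n$ be the number of trees.

\begin{lem}\label{cyl}
There is a $d$, depending on $W$, such that $\gcd(\tau_n,\dots,\tau_{n-d+1})$ does not depend on $n$.
The limit of $\tau_n^{1/t_n}$ as $n\to\infty$ exists. As $W\to\infty$ this limit tends to $\beta$ for
triangular cylinders, and to $\gamma$ for square cylinders.
\end{lem}
\begin{proof}
Decompose $\Delta$ under rotation of the cylinder. The invariant functions give a block of
determinant $W$. Each $W$th root of unity $\zeta\ne1$ gives a tridiagonal block of size $n$. Thus
$$\tau_n=W\prod_{\zeta\ne1}\frac{\lambda_+^{n+1}-\lambda_-^{n+1}}{\lambda_+-\lambda_-},$$
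where $\lambda_\pm=\lambda_\pm(\zeta)$ are the roots of
$$\lambda^2-(3-\zeta)\lambda+\zeta^{-1}\qquad\hbox{or}\qquad\lambda^2-(4-\zeta-\zeta^{-1})\lambda+1,$$
respectively. In both cases $|\lambda_+\lambda_-|=1$ and $|\lambda_++\lambda_-|>2$, so we may take
$|\lambda_+|>1>|\lambda_-|$.

The $\lambda_\pm$ are algebraic units. So $\tau_n$ is a linear combination of $n$th powers of units,
and satisfies an integer linear recurrence whose first and last coefficients are $\pm1$. Taking $d$ to
be its order gives the first assertion.

Next, $n^{-1}\log\tau_n\to\sum_{\zeta\neq1}\log|\lambda_+(\zeta)|$. By Jensen's formula, this sum
divided by $W$ tends to the mean of $\log|3-x-y-(xy)^{-1}|$, or of $\log|4-x-x^{-1}-y-y^{-1}|$, over
the torus $|x|=|y|=1$. The second mean is the tree entropy $4\Cat/\pi=4\log\gamma$ of the square
lattice \cite{BP}. For the first, substitute $x=a^2/bc$, $y=b^2/ac$, and factor $a^3+b^3+c^3-3abc$
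into three linear forms. The mean is then three times that of $\log|1+x+y|$, which is $\log\beta$ by
Smyth's formula \cite{Smyth}.
\end{proof}

\subsection{Removing common factors}
The {\bf content} of a pair of integer polynomials is the greatest common divisor of all their
coefficients.

\begin{lem}\label{sieve}
Let $F_0,F_1\in\Z[k_1,\dots,k_r]$ have degree at most one in each variable, coefficients of absolute
value at most $H$, and content $c$. Suppose that $F_0\,\partial_iF_1-F_1\,\partial_iF_0\ne0$ for each
$i$. Then for every integer $K>4r$ there is a $k\in\{1,\dots,K\}^r$ with
$$\log\gcd\big(F_0(k),F_1(k)\big)\le\log c+O_r\Big(\frac{\log H}K+\log K\Big).$$
\end{lem}
\begin{proof}
We specialize one variable at a time. As polynomials in $k_1,\dots,k_{r-1}$, the $F_i$ have
coefficients $a_j+b_jk_r$. By the hypothesis for $i=r$, the vectors $(a_j,b_j)$ are not all
proportional. Let $c\,c_x$ be the content after setting $k_r=x$. Then $c_x$ divides a nonzero integer
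$D=(a_jb_{j'}-a_{j'}b_j)/c^2$, with $|D|\le2H^2$. For $x\ne x'$, the number $\gcd(c_x,c_{x'})$ divides
all $(x-x')b_j/c$ and all $(x-x')a_j/c$, so it divides $x-x'$.

Given a prime, choose $x^*\in\{1,\dots,K\}$ for which $c_{x^*}$ is divisible by its highest power. The
power of the prime in any other $c_x$ divides $x-x^*$, and $\prod_{x\ne x^*}|x-x^*|$ divides $(K-1)!$.
It follows that $\prod_{x=1}^Kc_x$ divides $D\,(K-1)!$. So at least half of the values $x$ satisfy
$$\log c_x\le\frac{2\log(2H^2)}K+2\log K.$$
Each polynomial $F_0\,\partial_iF_1-F_1\,\partial_iF_0$ with $i<r$ has degree at most $2$ in $k_r$, so
it vanishes identically for at most two values of $x$. We can therefore choose an $x$ which satisfies
the bound and preserves the hypothesis. The new coefficients are at most $2KH$ in absolute value.
Repeat $r$ times.
\end{proof}

We can now prove the result announced in the introduction.

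\begin{thm}\label{main}
For every $N$ we have $S(N)\le\gamma^N$ and $T(N)\le\beta^N$. Moreover
$$\lim_{N\to\infty}S(N)^{1/N}=\gamma,\qquad\lim_{N\to\infty}T(N)^{1/N}=\beta.$$
\end{thm}
\begin{proof}
The upper bounds follow from Lemma \ref{divide} and Theorem \ref{treebound}.

For the lower bounds, fix $W$, take $d$ from Lemma \ref{cyl}, and consider a cylinder of either kind
with $n>d$. Implied constants will depend only on $W$. Let $E$ be the edge set of the simple undirected
graph induced on the root and the layers $1,\dots,d$. This graph is $2$-connected and does not depend
on $n$.

For each $e\in E$, add $k_e$ parallel edges to the square cylinder, or $k_e$ pairs of opposite arcs to
the triangular cylinder. In the second case we draw them beside an existing arc with alternating
directions, so that the result is a dimap. The reduced Laplacian becomes
$$\Delta(k)=\Delta+\sum_{e\in E}k_eb_eb_e^T.$$
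Its determinant has degree at most one in each $k_e$. The coefficient of $\prod_{e\in E'}k_e$ is zero
unless $E'$ is a forest, and in that case it is the positive number of trees of the cylinder with $E'$
contracted. To see this, make a unimodular change of basis after which the $b_e$, $e\in E'$, are
coordinate vectors. In particular, the coefficients are at most $e^{O(n)}$. They include
$\tau_n,\dots,\tau_{n-d+1}$, since contracting the root with the first $j$ layers gives the cylinder of
length $n-j$.

Fix $e_0\in E$ and write $\det\Delta(k)=F_0+k_{e_0}F_1$, where $F_0,F_1$ are polynomials in the other
variables. By Lemma \ref{cyl} their content is $O(1)$. When $k_{e_0}=0$, the resistance of an arc or
edge along $e_0$ is $F_1/F_0$.

This ratio depends on each remaining variable $k_e$. Indeed, take a cycle in $E$ through $e$ and $e_0$,
and let the variables of its other edges tend to infinity, which contracts those edges. In the limit
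$e$ is parallel to $e_0$, so $F_0/F_1$ is $k_e$ plus a function of the other variables.

Lemma \ref{sieve} therefore applies, with $\log H=O(n)$ and $K=\lceil\sqrt n\,\rceil$. It gives
positive integers $k_e\le K$ such that $\gcd(F_0(k),F_1(k))\le e^{O(\sqrt n)}$. Since
$F_0(k)\ge\tau_n$, the resistance has denominator at least $\tau_ne^{-O(\sqrt n)}$. By Lemma
\ref{build} there is a prime dissection with at most $t_n+O(\sqrt n)$ tiles and side at least
$\tau_ne^{-O(\sqrt n)}$.

Given $N$, take the largest $n$ for which this bound on the number of tiles is at most $N$. Then
$t_n=N-O(\sqrt N)$. So the lower limit of $S(N)^{1/N}$, respectively $T(N)^{1/N}$, is at least
$\lim_n\tau_n^{1/t_n}$. Letting $W\to\infty$ and using Lemma \ref{cyl} completes the proof.
\end{proof}

\end{document}
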